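\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Int}{\mathbb Z}
\newcommand{\Comp}{\mathbb C}
\newcommand{\Ratn}{\mathbb Q}
\newcommand{\Tor}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kzero}{\mathrm{K}_0}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Cont}{\mathrm{C}}
\newcommand{\Coh}{\mathrm{H}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{The Cuntz semigroup of a Villadsen algebra}
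\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that Cuntz comparison in a Villadsen algebra of the first type is completely determined by the $\Kzero$-group together with one numerical function, a Borsuk--Ulam index in complex cobordism. The same is true for every simple unital AH algebra with diagonal maps, and for the C*-algebra of every free minimal $\Int^d$-action.
\end{abstract}

\maketitle

\section{Introduction}

The Cuntz semigroup of a simple unital finite exact $\mathcal Z$-stable C*-algebra can be read off from K-theory and traces (\cite{BPT}). This fails for the algebras of Villadsen and Toms (\cite{Vill}, \cite{Toms}). The additional information is needed for classification: the isomorphism theorems of \cite{ELN} and \cite{EN-II} use one part of it, the radius of comparison and its refinement to a function. To compute the whole semigroup for these algebras is Problems 16.1 and 16.2 of \cite{GP}, and the question is raised again in \cite{EN-II}. It is known that a large enough gap in trace forces comparison (\cite{Niu-MD}), and that Chern classes may prevent comparison when the gap is smaller. In this paper, we shall give a condition which is both necessary and sufficient.

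Let $h\in\Mat_n(\Cont(X))$ be self-adjoint. The pure states of $\Mat_n(\Cont(X))$ which are non-negative on $h$ form a compact subset of $X\times\Comp\PP^{n-1}$. Define the \emph{index} of $h$ to be the least $r$ such that the $r$th power of the hyperplane class vanishes in the complex cobordism of this set. For a self-adjoint matrix $h$ over an AH algebra with diagonal maps, define the \emph{mean index} $\iota(h)$ to be the infimum of the normalized indices of the elements $h'>h$ which come from finite stages (Section \ref{sec-comp}).

\begin{thm}[Theorem \ref{thm-AH}]\label{intro-1}
Let $A$ be an infinite-dimensional simple unital AH algebra with diagonal maps, and let $a\in\Mat_l(A)$ and $b\in\Mat_n(A)$ be self-adjoint. Then $a_+\precsim b_+$ if, and only if, either $a_+$ and $b_+$ are equivalent to projections with the same $\Kzero$-class, or
$$\iota\big((a-\eta)\oplus(-b)\big)<n,\quad \eta>0.$$
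\end{thm}

Nothing is assumed about the dimension growth. If the dimension growth is slow, then index and rank agree asymptotically, and the inequality becomes the usual strict comparison by traces. For a Villadsen algebra, the inequality can be written at the stage where $a$ and $b$ are given. It then says that a topological defect must be exceeded by the surplus of rank at the evaluation points:

\begin{thm}[Theorem \ref{thm-V}]
Let $A=\varinjlim\Mat_{m_i}(\Cont(X^{d_i}))$ be a Villadsen algebra with coordinate projections of multiplicity one. Let $\gamma=\lim d_i/m_i$, and let $\nu_i$ be the measure on $X^{d_i}$ which counts the point evaluations. If $a$ and $b$ belong to the $i$th stage, then the inequality of Theorem \ref{intro-1} is equivalent to
$$\frac{\gamma}{d_i}\Big(\ind_\infty\big((a-\eta)\oplus(-b)\big)-nm_i\Big)<\int\big(\rank b_+(x)-\rank\chi_{[\eta,\infty)}(a(x))\big)\,d\nu_i(x).$$
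\end{thm}

Here $\ind_\infty$ is the growth rate of the index under external direct sums. In the absence of torsion, it is the height of a single class in ordinary cohomology (Lemma \ref{rational}). These two theorems apply to the example of \cite{Toms}. The method also applies to transformation group C*-algebras, with the mean index defined along F{\o}lner sets:

\begin{thm}[Theorem \ref{thm-dyn}]
The conclusion of Theorem \ref{intro-1} holds for $\Cont(X)\rtimes\Gamma$ whenever a countably infinite amenable group $\Gamma$ acts freely and minimally, with the uniform Rokhlin property and Cuntz comparison of open sets. In particular, it holds for all free minimal $\Int^d$-actions.
\end{thm}

The main step is an asymptotic converse to the Borsuk--Ulam inequality, for families of subspaces whose dimension varies from point to point (Theorem \ref{converse}). The variation of dimension is essential, since for a contractible seed space all vector bundles are trivial. It is dealt with by a splitting of the cobordism of Stiefel manifolds which is natural across dimensions (Lemma \ref{stiefel}).

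The closest earlier work is \cite{OAI-top} and \cite{OAI-rc}, where complex cobordism is applied to large Cartesian powers in order to prove that the radius of comparison of a minimal homeomorphism algebra is half the mean dimension. That equality was extended in \cite{EN-md} to the two classes of algebras considered here. The idea that a class which vanishes in cobordism ceases to obstruct in a large power is found in those papers, although their theorems are not used below. The index is the cobordism version of that of Fadell and Rabinowitz (\cite{FR}). The use of joins goes back to Schwarz (\cite{Schwarz}), the splitting is modelled on that of Miller (\cite{Miller}), and the device of a generic matrix which absorbs a few exceptional coordinates appears in \cite{EN-md}.

\section{The index of a self-adjoint matrix}

Throughout, $X$ is a non-empty compact metrizable space. For self-adjoint elements of a unital C*-algebra, $h<h'$ will mean that $h'-h$ is positive and invertible. If $h\leq h'$, then $h_+^3\leq h_+h'_+h_+$, and so $h_+\precsim h'_+$. In particular, $(h+h')_+\precsim h_+\oplus h'_+$ for any self-adjoint $h$ and $h'$. For $t\leq n$, a \emph{Vandermonde matrix} will mean a scalar $t\times n$ matrix any $t$ columns of which are linearly independent.

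Complex cobordism $\MU^*$ is extended to compact spaces in the \v{C}ech manner. It is then continuous: a class which vanishes on the intersection of a decreasing sequence of compact sets vanishes on one of them. Denote by $y\in\MU^2(\Comp\PP^{n-1})$ the Euler class of the hyperplane bundle. It is a unit multiple of the Euler class of the tautological bundle.

\begin{defn}
Let $h\in\Mat_n(\Cont(X))$ be self-adjoint. Denote by $N(h)_x$ the spectral subspace of $h(x)$ for $[0,\infty)$, and consider the compact subsets of $X\times\Comp\PP^{n-1}$,
$$Q(h)=\{(x,[v]):\langle h(x)v,v\rangle\geq0\}\quad\textrm{and}\quad P(h)=\{(x,[v]):v\in N(h)_x\}.$$
The \emph{index} $\ind(h)$ is the least $r\geq 0$ such that $y^r=0$ in $\MU^{2r}(Q(h))$. The \emph{width} $w(h)$ is the least $r$ such that $h<T^*T$ for some $T\in\Mat_{r\times n}(\Cont(X))$. Write
$$h^{\times k}(x_1,...,x_k)=h(x_1)\oplus\cdots\oplus h(x_k),\quad (x_1,...,x_k)\in X^k.$$
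\end{defn}

Note that $h_+\precsim 1_{w(h)}$, that $w$ is monotone and subadditive on direct sums, and that neither $\ind$ nor $w$ increases under pull-back.

\begin{lem}\label{basic}
Let $h$ and $h'$ be self-adjoint matrices over $\Cont(X)$.
\begin{enumerate}
\item The index is unchanged if $Q(h)$ is replaced by $P(h)$.
\item $\ind(h+\delta)=\ind(h)$ for all small $\delta>0$.
\item If $h\leq h'$, or if $h<z^*h'z$ for some matrix $z$ over $\Cont(X)$, then $\ind(h)\leq\ind(h')$. In particular, $\ind(h)\leq w(h)$.
\item $\ind(h\oplus h')\leq\ind(h)+\ind(h')$, and $\ind(h\oplus1_t)=\ind(h)+t$.
\item If $h'$ is diagonal, with at least $t$ strictly positive entries at each point, then $\ind(h\oplus h')\geq\ind(h)+t$.
\item $w(h)\leq r$ if, and only if, there is $T\in\Mat_{r\times n}(\Cont(X))$ such that each $T(x)$ is injective on $N(h)_x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The invertible matrices $e^{-th_-}$, $t\geq0$, map $Q(h)$ homeomorphically onto a decreasing family of compact sets with intersection $P(h)$, and they preserve the tautological bundle. Now use continuity. Statement (2) also follows from continuity.

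(3) The first case is clear. In the second, $[v]\mapsto[z(x)v]$ is a well-defined map $Q(h)\to Q(h')$ which preserves the tautological bundle.

(4) Choose $\delta$ as in (2) for both $h$ and $h'$. The set $Q(h\oplus h')$ is covered by the two open sets of points $(x,[v:v'])$ defined by $\langle(h+\delta)v,v\rangle>0$ and by $\langle(h'+\delta)v',v'\rangle>0$. On these, $y$ is pulled back from $Q(h+\delta)$ and $Q(h'+\delta)$ respectively. Shrink them to a closed cover. The classes $y^{\ind(h)}$ and $y^{\ind(h')}$ vanish on the respective sets, and so their product is zero.

For the equality, we may take $t=1$. The complement of $X\times\{[0:1]\}$ in $P(h\oplus1)$ is the total space of the hyperplane bundle over $P(h)$. The Thom isomorphism thus gives a map $\MU^{*}(P(h))\to\MU^{*+2}(P(h\oplus1))$, which sends $y^r$ to $y^{r+1}$. It is injective, since $X\times\{[0:1]\}$ is a retract of $P(h\oplus 1)$.

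(5) Let $R$ be a Vandermonde matrix with $t$ rows, and put $z=\lambda h'_+R^*$. Then $z$ is injective at each point, and $z^*h'z>1_t$ for large $\lambda$. So $1\oplus z$ maps $Q(h\oplus1_t)$ into $Q(h\oplus h')$, and (4) applies.

(6) If $h<T^*T$, then $T$ is injective on $N(h)$. Conversely, if $T$ is injective on $N(h)$, then, by compactness, it is uniformly bounded below on $N(h+\delta)$ for some $\delta>0$. Let $g$ be a continuous function which is $0$ on $(-\infty,-\delta]$ and $1$ on $[0,\infty)$. Then $h<\lambda^2g(h)T^*Tg(h)$ for large $\lambda$.
\end{proof}

\begin{rem}\label{bundle}
With $v=\max_x\dim N(h)_x$, one has $v\leq\ind(h)\leq v+\frac12\dim(X)$, because $P(h)$ contains $\Comp\PP^{v-1}$ and has dimension at most $\dim(X)+2v-2$. If $N=N(h)$ is a vector bundle of rank $v\geq1$, then the projective bundle theorem gives
$$\ind(h)=v+\max\{j:\mathrm c_j(-N)\neq0\},$$
where the Chern classes are taken in $\MU^*(X)$.
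\end{rem}

\section{Sections of joins}

Let $\mathcal P$ be a finite partially ordered set, and let $\dim(\mathcal P)$ denote the dimension of its nerve. A \emph{diagram} will mean a functor from $\mathcal P$ to the $\infty$-category of spaces or of spectra. Joins, smash products, and connectivity are understood objectwise. A \emph{section} of a diagram of spaces $G$ is a point of $\holim G$. If $\mathcal P$ is the set of cells of a product of simplicial complexes and $G$ is a strict functor, then a section is a family of maps $s_\sigma:\sigma\to G(\sigma)$, defined on the closed cells, which is compatible with the inclusions of faces.

Suppose that $\dim(\mathcal P)\leq d$. By obstruction theory, a $d$-connected diagram of spaces has a section. Similarly, if a diagram of spectra has its homotopy groups in degrees at least $c$, then its homotopy limit has them in degrees at least $c-d$.

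For a diagram of spaces $G$, denote by $\overline G$ the cofibre of the map from $\Sigma^\infty G_+$ to the sphere spectrum $\mathbb S$, and by $e_G\in\pi_0\holim\overline G$ the class of $\mathbb S\to\overline G$. The map $G*H\to\mathrm{pt}$ is the pushout product of $G\to\mathrm{pt}$ and $H\to\mathrm{pt}$, and hence
\begin{equation}\label{join}
\overline{G*H}\simeq\overline G\wedge\overline H\quad\textrm{and}\quad e_{G*H}=e_G\wedge e_H.
\end{equation}
Let us say that $G$ has an \emph{$\MU$-section} if the unit of $\MU$ lifts to $\holim(\MU\wedge G_+)$, or, equivalently, if $e_G$ maps to zero in $\pi_0\holim(\MU\wedge\overline G)$.

Let $I$ be the fibre of $\mathbb S\to\MU$. Recall that an element of $\pi_*(Z)$ has Adams--Novikov filtration at least $s$ if it lifts to $\pi_*(I^{\wedge s}\wedge Z)$. We shall use the following form of the nilpotence theorem of \cite{DHS}, which is due to Hopkins and Smith.

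\begin{thm}[see \cite{Mathew} and Appendix B of \cite{BHS}]\label{HS}
For any $\eps>0$, there is $C$ with the following property: if $Z$ is a connective spectrum, then every element of $\pi_d(Z)$ of Adams--Novikov filtration at least $\eps d+C$ is zero.
\end{thm}

(The statement for each prime $p$ separately implies the integral one. Indeed, at $p$, the filtration may be computed with $\mathrm{BP}$, and so an element of filtration greater than $d/(2p-3)$ vanishes. Thus $C=1$ serves for all but finitely many primes.)

\begin{lem}\label{genus}
For any $\eps>0$, there is $C$ with the following property: if $\dim(\mathcal P)\leq d$ and $G$ has an $\MU$-section, then the $m$-fold join $G^{*m}$ has a section for some $m\leq\eps d+C$.
\end{lem}

\begin{proof}
First, let $K$ be a $c$-connected diagram, $c\geq1$, with $e_K=0$. Then there is a $2c$-connected diagram which maps to $K$. Indeed, let $K'$ be the fibre of $\Omega^\infty\Sigma^\infty K_+\to\Omega^\infty\mathbb S$ over $1$. Since $e_K=0$, the diagram $K'$ has a section. By the Freudenthal theorem, the fibres of $K\to K'$ are $2c$-connected, and so we may take the pull-back of this map along the section.

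Choose $L\geq1$ with $2^{-L}\leq\eps/2$. Let $C_0$ be given by Theorem \ref{HS} for $\eps/2L$, and put $s=\lceil\eps d/2L+C_0\rceil$ and $H=G^{*s}$. The class $e_G$ lifts to $I\wedge\overline G$, and so, by \eqref{join}, $e_H$ lifts to $I^{\wedge s}\wedge\overline H$. Since a finite homotopy limit commutes with smashing with $I^{\wedge s}$, the class $e_H$ has filtration at least $s$. The spectrum $\Sigma^d\holim\overline H$ is connective, and therefore $e_H=0$.

The spaces $G(\sigma)$ are non-empty, as $G$ has an $\MU$-section. So, with $c=\lceil2^{-L}d\rceil+1$, the diagram $G_0=G^{*(c+2)}$ is $c$-connected. Suppose that $G_i$ is $2^ic$-connected. Then so is $G_i*H$, and $e_{G_i*H}=0$ by \eqref{join}. By the first paragraph, there is a $2^{i+1}c$-connected diagram $G_{i+1}$ which maps to $G_i*H$. The diagram $G_L$ is $d$-connected, and hence has a section. It maps to $G^{*m}$, where
$$m=c+2+Ls\leq\eps d+L(C_0+1)+4.\qedhere$$
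\end{proof}

\section{A converse to the Borsuk--Ulam inequality}

The purpose of this section is to reverse the inequality $\ind(h)\leq w(h)$ asymptotically.

\begin{thm}\label{converse}
Let $h\in\Mat_n(\Cont(X))$ be self-adjoint, and let $\eps>0$. There is $C$ such that
$$w(h^{\times k})\leq(\ind(h)+\eps)k+C,\quad k=1,2,....$$
\end{thm}

Denote by $\mathcal V$ the topological category of finite-dimensional complex vector spaces and injective linear maps, regarded as an $\infty$-category. The circle $\Tor$ acts on each $V\in\mathcal V$ by scalars, and so the projective spaces $\PP(V)$ map naturally to $B\Tor$, and carry the class $y$.

\begin{lem}\label{stiefel}
Let $r\geq1$, let $\dim(\mathcal P)\leq2r$, and let $\sigma\mapsto E_\sigma$ be a functor $\mathcal P^{\mathrm{op}}\to\mathcal V$. If $y^r$ vanishes on $\hocolim\PP(E_\sigma)$, then the diagram of Stiefel manifolds
$$F(\sigma)=\{\textrm{injective linear maps } E_\sigma\to\Comp^r\}$$
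has an $\MU$-section.
\end{lem}

\begin{proof}
Write $V=E_\sigma$ and $F=F(\sigma)$. Put $v=\dim V$ and $g=r-v$, and note that $g\geq0$ by the hypothesis. With $S^{-V}$ the dual of the sphere $S^V$, consider the diagrams of $\MU$-modules
$$M_j=\Sigma^{j(2r+j)}\big(\MU\wedge S^{-V\otimes\Comp^j}\big)_{h\mathrm U(j)},\quad j=0,1,...,r.$$
In particular, $M_0=\MU$. We shall construct a map of diagrams
$$\Phi=(\Phi_j):\MU\wedge F_+\to M_0\oplus\cdots\oplus M_r,$$
with $\Phi_0$ the augmentation, whose cofibre has its homotopy groups in degrees at least $2r+1$. Since $\dim(\mathcal P)\leq2r$, the element $(1,0,...,0)$ will then lift to $\holim(\MU\wedge F_+)$, as required.

\emph{Construction of $\Phi$.} Fix null-homotopies of $y^r$ on $\Comp\PP^{r-1}$ and on $\hocolim\PP(E_\sigma)$. Pull them back to $F\times\PP(V)$, along the evaluation map and the projection respectively. Their difference is a map
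$$\beta:\MU\wedge F_+\to\Sigma^{2r-1}\MU^{\PP(V)},$$
natural in $\sigma$. Let $D=\MU^{S(V)}$ be the function spectrum of the unit sphere of $V$. There is a natural $\Tor$-equivariant cofibre sequence $\MU\wedge S^{-V}\to\MU\to D$. Since $S(V)$ is a finite free $\Tor$-complex, the norm map $\Sigma D_{h\Tor}\to D^{h\Tor}=\MU^{\PP(V)}$ is an equivalence. The boundary map therefore gives a natural map
$$\partial:\Sigma^{2r-1}\MU^{\PP(V)}\simeq\Sigma^{2r}D_{h\Tor}\to M_1,$$
with fibre $\Sigma^{2r}\MU\wedge B\Tor_+$. Put $\Phi_1=\partial\circ\beta$. For $j\geq2$, let $\Phi_j$ be the composite
$$\MU\wedge F_+\to M_1^{\otimes j}=\Sigma^{j(2r+1)}\big(\MU\wedge S^{-V\otimes\Comp^j}\big)_{h\Tor^j}\to M_j,$$
with the tensor power taken over $\MU$. The first map is the diagonal of $F$ followed by $\Phi_1^{\otimes j}$. The second is the cap product with
$$y^\rho:=y_1^{j-1}y_2^{j-2}\cdots y_{j-1}\in\MU^{j(j-1)}(B\Tor^j),$$
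followed by the map of homotopy orbits for $\Tor^j\subseteq\mathrm U(j)$. Both are natural in $\sigma$.

\emph{The map $\Phi_1$ in cohomology.} Fix $\sigma$. For an $\MU$-module $M$, write $\Coh^*(M)$ for the graded group of $\MU$-module maps from $M$ to $\mathrm H\Int$, so that $\Coh^*(\MU\wedge F_+)=\Coh^*(F;\Int)$. By the Thom isomorphism, $\Coh^*(M_1)$ is $\Int[y]$, shifted up by $2g+1$. Denote by $\beta_i\in\Coh^{2(g+i)+1}(F;\Int)$ the image of $y^i$. In view of the fibre of $\partial$, the class $\beta_i$, for $i<v$, is up to sign the coefficient of $y^{v-1-i}$ in $\beta\in\Coh^{2r-1}(F\times\PP(V);\Int)$. For $i\geq v$, it is zero.

The ring $\Coh^*(F;\Int)$ is an exterior algebra with one generator in each of the degrees $2g+1,2g+3,...,2r-1$. Let us check that $\beta_0,...,\beta_{v-1}$ are such generators. Regard $V$ as a subspace of $\Comp^r$. Projective spaces have no odd cohomology, and so the two null-homotopies are unique in integral cohomology. Hence $\beta$ is the difference class of two nowhere zero sections of the bundle $\mathrm{Hom}(\ell,\Comp^r)$ over the space of pairs $(T,\ell)\in F\times\PP(V)$: the restriction $T|_\ell$ and the inclusion.

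Consider the map $\psi:\Tor\times\Comp\PP^{r-1}\to F$ which sends $(\lambda,\ell')$ to the restriction to $V$ of the unitary equal to $\lambda$ on $\ell'$ and to $1$ on its complement. After pull-back by $\psi$, the two sections are antipodal exactly where $\lambda=-1$ and $\ell'=\ell$, and they are so transversally. The Poincar\'e dual of this submanifold is $\pm u\sum_aq^{r-1-a}y^a$, where $u$ generates $\Coh^1(\Tor)$ and $q$ is the hyperplane class of $\Comp\PP^{r-1}$. So $\psi^*(\beta_i)=\pm uq^{g+i}$, which is not divisible. Since $\psi^*$ kills the product of any two odd classes, $\beta_i$ is a generator modulo decomposables.

\emph{The map $\Phi_j$ in cohomology.} By the Thom isomorphism, $\Coh^*(M_j)$ is a shifted copy of the symmetric polynomials in $y_1,...,y_j$. Up to an overall sign, $\Phi_j^*$ multiplies a symmetric polynomial $f$ by $y^\rho$, and then applies
$$y_1^{i_1}\cdots y_j^{i_j}\mapsto\beta_{i_1}\cdots\beta_{i_j}.$$
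Antisymmetrization identifies $\bigwedge^j\Int[y]$ with the alternating polynomials, and takes $fy^\rho$ to $f\prod_{a<b}(y_a-y_b)$. Thus $f\mapsto fy^\rho$ induces an isomorphism of the symmetric polynomials onto $\bigwedge^j\Int[y]$. Up to signs, $\Phi^*$ is therefore the map
$$\bigoplus_{j\leq r}\textstyle\bigwedge^j\Int[y]\to\Coh^*(F;\Int),\quad y^i\mapsto\beta_i.$$
It is surjective, and its kernel is spanned by the monomials involving some $y^i$ with $i\geq v$. These have degree at least $2r+1$. All the groups are free and of finite type, and the modules are bounded below. By the Hurewicz theorem, the cofibre of $\Phi$ has no homotopy below degree $2r+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Put $r=\ind(h)$. Let us make two reductions.

First, we may assume that $X$ is a cube. Embed $X$ in the Hilbert cube, extend $h$ to a self-adjoint function $\tilde h$, and put $h_t=\tilde h-t\,\mathrm{dist}(\cdot,X)$. The sets $Q(h_t)$ decrease to $Q(h)$, and so $\ind(h_t+\delta)=r$ for some $t$ and some $\delta>0$. Choose $h'$, depending on finitely many coordinates, with $h_t\leq h'\leq h_t+\delta$. As a function on a finite-dimensional cube, $h'$ has index $r$, and $w(h^{\times k})\leq w(h'^{\times k})$.

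Second, we may assume that $r\geq1$ and $2r\geq\dim(X)$. Indeed, this holds for $h\oplus1_t$ if $t$ is large. Granting the theorem for $h\oplus1_t$, with $\eps/2$, we find $k_0$ and a matrix function which is injective as a map
$$N(h^{\times k_0})\oplus\Comp^{tk_0}\to\Comp^{\lfloor(r+\eps)k_0\rfloor}\oplus\Comp^{tk_0}.$$
Apply it to $p$ successive groups of $k_0$ coordinates, using the same summand $\Comp^{tk_0}$ each time. This gives $w(h^{\times pk_0})\leq(r+\eps)pk_0+tk_0$. Any remaining coordinates add at most $nk_0$ to the width.

Now, choose $\delta>0$ with $\ind(h+2\delta)=r$. For a simplex $\sigma$ of a triangulation of $X$, denote by $\St(\sigma)$ the union of the closed simplices containing $\sigma$. Triangulate so finely that, for each vertex $p$, there is $t_p\in(\delta,2\delta)$ such that $h+t_p$ is invertible on $\St(p)$. Let $\mathcal P$ be the set of simplices, and put
$$t_\sigma=\min_{p\in\sigma}t_p\quad\textrm{and}\quad E_\sigma=N(h+t_\sigma)|_{\St(\sigma)}.$$
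Then $E_\sigma$ is a vector bundle over a contractible space, and $E_\sigma\subseteq E_\tau$ whenever $\tau$ is a face of $\sigma$. Vector bundles over contractible compact polyhedra, with fibrewise injective maps, form a topological category equivalent to $\mathcal V$. So we have a functor $\mathcal P^{\mathrm{op}}\to\mathcal V$. All the spaces $\PP(E_\sigma)$ lie in $Q(h+2\delta)$, and hence $y^r$ vanishes on their homotopy colimit.

Let $B(\sigma)$ be the Banach space of fibrewise linear maps $E_\sigma\to\Comp^r$, and let $F(\sigma)\subseteq B(\sigma)$ consist of the fibrewise injective ones. These are diagrams under restriction, and, by Lemma \ref{stiefel}, $F$ has an $\MU$-section. Taking external products, we see that the diagram
$$G(\sigma_1,...,\sigma_k)=F(\sigma_1)\times\cdots\times F(\sigma_k)$$
over $\mathcal P^k$ has one too. Since $\dim(\mathcal P^k)=k\dim(X)$, Lemma \ref{genus} gives a section of $G^{*m}$ with $nm\leq\eps k+C$, where $C$ does not depend on $k$.

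Let $W(\sigma_1,...,\sigma_k)$ be the set of $(s_j)\in\prod_jB(\sigma_j)$ such that $s_j\in F(\sigma_j)$ for all but at most $m-1$ values of $j$. There is a map of diagrams $G^{*m}\to W$, defined as follows. Given points $s^{(1)},...,s^{(m)}$ of $G$ with weights $\theta_1,...,\theta_m$, divide $[0,k]$ into consecutive intervals $J_1,...,J_m$ of lengths $k\theta_1,...,k\theta_m$, and put
$$s_j=\sum_{i=1}^m\mathrm{length}(J_i\cap[j-1,j])\,s^{(i)}_j.$$
Unless one of the $m-1$ division points lies in $(j-1,j)$, the element $s_j$ is one of the $s_j^{(i)}$. Hence $W$ has a section.

Let $g$ be a continuous function which is $0$ on $(-\infty,-\delta]$ and $1$ on $[0,\infty)$. For $x\in\sigma_1\times\cdots\times\sigma_k$, let $(s_j)$ be the value of the section at $x$, and put
$$T_j(x)=(s_j)_{x_j}\circ g(h(x_j))\in\Mat_{r\times n}(\Comp).$$
This makes sense, as the range of $g(h(x_j))$ lies in $E_{\sigma_j}$. The definitions agree on common faces, and so $T_j$ is continuous on $X^k$. At each $x$, the matrix $T_j(x)$ is injective on $N(h)_{x_j}$ for all but at most $m-1$ values of $j$. Thus a vector of $N(h^{\times k})_x$ which is killed by $\bigoplus_jT_j(x)$ has fewer than $nm$ non-zero entries. Let $R$ be a Vandermonde matrix with $\min\{nm,nk\}$ rows and $nk$ columns. Then $(\bigoplus_jT_j,R)$ is injective on $N(h^{\times k})$, and by Lemma \ref{basic}(6),
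$$w(h^{\times k})\leq rk+nm\leq(r+\eps)k+C.\qedhere$$
\end{proof}

\section{A comparison theorem}\label{sec-comp}

Let us first isolate the C*-algebraic argument, since it will be used twice. Recall that a C*-algebra $A$ of stable rank one has cancellation of projections, and also weak cancellation (Theorem 4.3 of \cite{RW}): if $a,b,c$ are positive matrices over $A$ and $a\oplus c\precsim b\oplus(c-\delta)_+$ for some $\delta>0$, then $a\precsim b$.

Let $\mathcal A$ be a unital *-algebra which maps unitally onto a dense subalgebra of $A$. Inequalities and Cuntz relations between matrices over $\mathcal A$ will refer to their images. Let $\iota_0$ be a function from the self-adjoint matrices over $\mathcal A$ to $[0,\infty)$, and consider the following properties:
\begin{enumerate}
\item[(I1)] $\iota_0(1_n)=n$, and $\iota_0(h)\leq\iota_0(h')$ whenever $h<z^*h'z$ for some matrix $z$ over $\mathcal A$.
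\item[(I2)] For each non-zero $c\in A^+$, there are a self-adjoint $f\in\mathcal A$ and $\delta>0$ such that $(f+\delta)_+\precsim c$, and $\iota_0(h\oplus f)>\iota_0(h)$ for all $h$.
\item[(I3)] If $\iota_0(h)<n$, where $n\in\mathbb N$, then $h_+\precsim1_n$.
\end{enumerate}
For a self-adjoint matrix $h$ over $A$, put
\begin{equation}\label{iota}
\iota(h)=\inf\{\iota_0(h'): h'\textrm{ is a self-adjoint matrix over }\mathcal A,\ h'>h\}.
\end{equation}

\begin{lem}\label{abstract}
Assume that $A$ has stable rank one and that {\rm(I1)--(I3)} hold. Let $a\in\Mat_l(A)$ and $b\in\Mat_n(A)$ be self-adjoint. Then $a_+\precsim b_+$ if, and only if, one of the following holds:
\begin{enumerate}
\item[(a)] $a_+$ and $b_+$ are Cuntz equivalent to projections with the same $\Kzero$-class;
\item[(b)] $\iota((a-\eta)\oplus(-b))<n$ for every $\eta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $h_\eta=(a-\eta)\oplus(-b)$. Condition (a) is sufficient by cancellation of projections. Assume (b), and fix $\eta$. There are $h'$ over $\mathcal A$ and $\delta>0$ with $h_\eta+2\delta\leq h'$ and $\iota_0(h')<n$. By (I3), and since $b_++(\delta-b)_+$ is invertible,
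$$(a-\eta)_+\oplus(2\delta-b)_+\precsim h'_+\precsim1_n\precsim b_+\oplus(\delta-b)_+.$$
By weak cancellation, $(a-\eta)_+\precsim b_+$. As $\eta$ is arbitrary, $a_+\precsim b_+$.

Conversely, assume that $a_+\precsim b_+$ and that (a) fails, and fix $\eta$. There is a non-zero positive $c$ such that
$$(a-\eta/2)_+\oplus c\precsim b_+.$$
Indeed, if the spectrum of $a$ meets $(0,\eta/2)$, take a function of $a$ supported in that interval. Otherwise $a_+$ is equivalent to a projection $p$. Then $b_+\sim p\oplus c$ for some $c$ (Proposition 2.2 of \cite{PT}), and $c\neq0$ as (a) fails. Passing to a diagonal entry, we may take $c\in A^+$.

Let $f$ be given by (I2), and put $x=(a-\eta)\oplus f$. Then $(x+\delta)_+\precsim b_+\sim b_+^3$ for some $\delta>0$. Choose $s_0$ with $\Vert s_0^*b_+^3s_0-(x+\delta)_+\Vert<\delta$, and put $s=b_+s_0$, so that $x<s^*bs$. Then, for large $\lambda$,
$$x\oplus(-b)<T^*T,\quad\textrm{where } T=\lambda\,(s,\,-1_n).$$
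To see this, represent $A$ faithfully. At the vector $(v,sv-u)$, the quadratic form of $x\oplus(-b)-T^*T$ has the value
$$\langle(x-s^*bs)v,v\rangle+2\,\mathrm{Re}\langle bsv,u\rangle-\langle(b+\lambda^2)u,u\rangle,$$
and this is uniformly negative definite for large $\lambda$. Permuting the summands and perturbing, we obtain $h'$ and $T'$ over $\mathcal A$ with $h'>h_\eta$ and $h'\oplus f<T'^*1_nT'$. By (I2) and (I1),
$$\iota(h_\eta)\leq\iota_0(h')<\iota_0(h'\oplus f)\leq n.\qedhere$$
\end{proof}

Now, let $A=\varinjlim(A_i,\phi_{i,j})$ be a unital AH algebra with diagonal maps. That is,
$$A_i=\bigoplus_s\Mat_{m_{i,s}}(\Cont(X_{i,s})),$$
with finitely many connected compact metrizable spaces $X_{i,s}$, and each component of $\phi_{i,j}$ is a unital map of the form
$$(f_s)_s\mapsto\mathrm{diag}\{f_{s_1}\circ\lambda_1,...,f_{s_k}\circ\lambda_k\},$$
where the maps $\lambda_1,...,\lambda_k$ are continuous. For a self-adjoint matrix $h$ over $A_i$, define
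$$\iota_0(h)=\lim_{j\to\infty}\max_s\frac{\ind(\phi_{i,j}(h)_s)}{m_{j,s}}.$$
By Lemma \ref{basic}(4), the sequence is decreasing. Let $\mathcal A$ be the algebraic inductive limit, and define the \emph{mean index} $\iota$ by \eqref{iota}. By Lemma \ref{basic}(2) and (3), it agrees with $\iota_0$ on the finite stages.

\begin{thm}\label{thm-AH}
Let $A$ be an infinite-dimensional simple unital AH algebra with diagonal maps, and let $a\in\Mat_l(A)$ and $b\in\Mat_n(A)$ be self-adjoint. Then $a_+\precsim b_+$ if, and only if, {\rm(a)} or {\rm(b)} of Lemma \ref{abstract} holds.
\end{thm}

\begin{proof}
By \cite{EHT}, $A$ has stable rank one. A strict inequality in $A$ between elements of $\mathcal A$ holds at some finite stage, and so (I1) follows from Lemma \ref{basic}(3).

For (I2), approximate $c$ by a positive element of some $A_i$, cut it down, and take a diagonal entry. This gives a positive diagonal element $g\in A_i$ whose image in $A$ is non-zero and subequivalent to $c$. Put $f=g-\delta$, with $\delta>0$ so small that $f_+$ is non-zero in $A$. By simplicity, the image of $f_+$ at some stage is non-zero at every point. Hence there is $\kappa>0$ such that, at all later stages and at every point, at least the fraction $\kappa$ of the diagonal entries of the image of $f$ are strictly positive. By Lemma \ref{basic}(5), $\iota_0(h\oplus f)\geq\iota_0(h)+\kappa$.

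For (I3), we may assume that $h$ is a matrix over $A_i$ with $\ind(h_s)\leq nm_{i,s}-1$ for all $s$. Consider a summand of $A_j$, of matrix size $m$, in which the $s$th summand of $A_i$ has multiplicity $k_s$. The image of $h$ there is, up to a permutation, a direct sum of pull-backs of the matrices $h_s^{\times k_s}$. By Theorem \ref{converse} with $\eps=1/2$, its width is at most
$$\sum_s(nm_{i,s}-\tfrac12)k_s+C=nm-\tfrac12\sum_sk_s+C,$$
where $C$ depends only on $h$. Since $A$ is simple and infinite-dimensional, the smallest matrix size of $A_j$ tends to infinity, and hence so does $\sum_sk_s$. For large $j$, the width is therefore at most $nm$ in every summand, and $h_+\precsim1_n$.
\end{proof}

\begin{rem}
The theorem determines the order on all of $\mathrm{Cu}(A)$. For $a,b\in(A\otimes\mathcal K)^+$, one has $a\precsim b$ exactly when each $(a-\eta)_+$ is subequivalent to some $(b-\delta)_+$, and these cut-downs are equivalent to matrices over $A$.

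Since $A$ has stable rank one, the theorem also classifies the countably generated Hilbert $A$-modules, for which isomorphism is Cuntz equivalence (\cite{CEI}). Likewise, it classifies positive elements up to approximate unitary equivalence, which holds for $a,b\in A^+$ exactly when $(a-t)_+\sim(b-t)_+$ for all $t\geq0$ (\cite{CE}). That K-theory and traces do not suffice for this was shown in \cite{CT}.
\end{rem}

\section{The Villadsen algebras}

Let $X$ be connected, and let $A$ be a simple limit of the algebras $A_i=\Mat_{m_i}(\Cont(X^{d_i}))$, where the $i$th map consists of the $d_{i+1}/d_i$ coordinate projections, each taken once, together with some point evaluations (\cite{Vill}, \cite{ELN}). Then $\phi_{i,j}$ consists of the $d_j/d_i$ coordinate projections and the evaluations at a list $E_{i,j}$ of points of $X^{d_i}$. Put
$$\gamma=\lim_{j\to\infty}\frac{d_j}{m_j}\quad\textrm{and}\quad\nu_i=\lim_{j\to\infty}\frac1{m_j}\sum_{x\in E_{i,j}}\delta_x.$$
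The second limit is increasing, since $E_{i,j+1}$ contains $m_{j+1}/m_j$ copies of $E_{i,j}$. So $\nu_i$ is an atomic measure, of total mass $1/m_i-\gamma/d_i$. By subadditivity, we may also define
$$\ind_\infty(h)=\lim_{k\to\infty}\frac1k\ind(h^{\times k}).$$

\begin{thm}\label{thm-V}
For a self-adjoint matrix $h$ over $A_i$,
\begin{equation}\label{formula}
\iota(h)=\frac\gamma{d_i}\ind_\infty(h)+\int\dim N(h)_x\,d\nu_i(x).
\end{equation}
Hence, if $a\in\Mat_l(A_i)$ and $b\in\Mat_n(A_i)$ are self-adjoint and {\rm(a)} of Lemma \ref{abstract} fails, then $a_+\precsim b_+$ in $A$ if, and only if, for all $\eta>0$,
$$\frac\gamma{d_i}\Big(\ind_\infty\big((a-\eta)\oplus(-b)\big)-nm_i\Big)<\int\big(\rank b_+(x)-\dim N(a-\eta)_x\big)\,d\nu_i(x).$$
\end{thm}

\begin{proof}
By Lemma \ref{basic}(1) and (4),
$$\ind(\phi_{i,j}(h))=\ind(h^{\times d_j/d_i})+\sum_{x\in E_{i,j}}\dim N(h)_x.$$
Divide by $m_j$ and let $j\to\infty$ to obtain \eqref{formula}. The second statement follows from Theorem \ref{thm-AH}, since $\dim N(-b)_x=nm_i-\rank b_+(x)$ and $\gamma/d_i+\nu_i(X^{d_i})=1/m_i$.
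\end{proof}

Denote by $\ind_\Ratn(h)$ the index defined with rational \v{C}ech cohomology in place of $\MU^*$.

\begin{lem}\label{rational}
For any self-adjoint matrix function $h$ on a compact metrizable space $Y$,
$$\ind_\Ratn(h)\leq\ind_\infty(h)\leq\ind(h).$$
If $P(h)$ is a finite polyhedron with torsion-free integral cohomology, then the three numbers are equal.
\end{lem}

\begin{proof}
Since $\ind_\Ratn\leq\ind$, the first inequality will follow if $\ind_\Ratn$ is additive on external direct sums. Let $\Lambda(h)$ be the kernel of $\Coh^*(Y;\Ratn)[y]\to\Coh^*(P(h);\Ratn)$. This is a free $\Ratn[y]$-module, and $\ind_\Ratn(h)$ is the unique $r$ with $y^r\in\Lambda(h)\setminus y\Lambda(h)$. The module $\Lambda(h)$ is also the image of the $\Tor$-equivariant cohomology of the pair formed by the unit discs and the unit spheres of $N(h)$. The pair of an external sum is the product of the pairs. Its K\"unneth sequence over $\Ratn[y]$ splits, and the torsion term maps to zero in a free module. Hence the module of the external sum of $h$ and $h'$ is $\Lambda(h)\otimes_{\Ratn[y]}\Lambda(h')$, and additivity follows. The second inequality holds by subadditivity.

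Under the last hypothesis, $\MU^*(P(h))$ is torsion free, and so it embeds in $\Coh^*(P(h);\Ratn)\otimes\MU^*$. There, $y$ is a unit multiple of the ordinary hyperplane class, and so $\ind(h)=\ind_\Ratn(h)$.
\end{proof}

For instance, one obtains the exact answer for the kind of elements used in \cite{Vill}, \cite{Toms}, and \cite{ELN}. For a virtual bundle $\xi$, denote by $\deg(\xi)$ the largest $j$ such that the ordinary Chern class $\mathrm c_j(\xi)$ is non-zero.

\begin{cor}
Let $Z\subseteq X^{d_i}$ be a finite connected polyhedron with torsion-free cohomology.
\begin{enumerate}
\item Assume that $Z\neq X^{d_i}$. Let $b\in\Mat_n(A_i)^+$ be invertible off $Z$, and equal on $Z$ to the projection onto a bundle $\xi$ of rank less than $nm_i$. A constant projection of rank $s$ over $X^{d_i}$ is subequivalent to $b$ in $A$ if, and only if,
$$\frac s{m_i}<\frac\gamma{d_i}\big(\rank(\xi)-\deg(\xi)\big)+\int\rank b(x)\,d\nu_i(x).$$
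\item Assume that $Z=X^{d_i}$. An element $\xi\in\Kzero(A_i)$ with non-zero image in $\Kzero(A)$ is positive there if, and only if,
$$\frac{\rank(\xi)}{m_i}>\frac\gamma{d_i}\deg(\xi).$$
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the point $0$ is not isolated in the spectrum of $b$, and so $b$ is not equivalent to a projection. The space $P(-b)$ is the projective bundle of $\xi^\perp$ over $Z$. By Remark \ref{bundle} and Lemma \ref{rational}, $\ind_\infty(-b)=nm_i-\rank(\xi)+\deg(\xi)$, and the constant projection adds $s$ to this number. In (2), write $\xi=[q]-[p]$, with $q\in\Mat_n(A_i)$ and $p\neq0$. For $\eta<1$, the family $N((p-\eta)\oplus(-q))$ is a bundle of class $nm_i-\xi$, and its index is again $nm_i-\rank(\xi)+\deg(\xi)$. Now apply Theorem \ref{thm-V} in both cases.
\end{proof}

\begin{rem}
In general, cobordism cannot be replaced by ordinary cohomology. Let $L$ be the standard line bundle over $B\Int/4$, with Euler class $x$, and put $\xi=2[L^{\otimes2}]-1$. The total integral Chern class of $\xi$ is $(1+2x)^2=1$. In the second Morava K-theory at the prime $2$, the cohomology of $B\Int/4$ is $K(2)^*[x]/(x^{16})$, and $\mathrm c_2(\xi)$ is a unit multiple of $x^8$. Take as seed space a finite skeleton on which this class is non-zero, with $m_1=d_1=1$ and $\gamma\geq1/2$. By the K\"unneth formula, the $2k$th Chern class of the $k$-fold external sum of $\xi$ is non-zero in $K(2)^*$, and hence in $\MU^*$. By Remark \ref{bundle} and Theorem \ref{thm-V}, $\xi$ is not positive in $\Kzero(A)$. However, it has trace $1$, and its integral Chern classes vanish at every stage.
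\end{rem}

\section{Transformation group C*-algebras}

Let a countably infinite amenable group $\Gamma$ act freely and minimally on $X$, and let $A=\Cont(X)\rtimes\Gamma$. Below, $\mu$ ranges over the invariant probability measures, and invariance of a finite subset of $\Gamma$ means approximate left invariance. Recall the following two properties (\cite{Niu-URP}).
\begin{itemize}
\item The \emph{uniform Rokhlin property} (URP): for any $\eps>0$, there are finitely many open sets $B_s$ and finite sets $F_s\subseteq\Gamma$, as invariant as desired, such that the sets $gB_s$, $g\in F_s$, are mutually disjoint and their union has measure greater than $1-\eps$ for every $\mu$.
\item \emph{Cuntz comparison of open sets} (COS): there are $\lambda_0>0$ and $m_0\in\mathbb N$ such that $f_1\precsim f_2\otimes1_{m_0}$ in $A$ whenever $f_1,f_2\in\Cont(X)^+$ and $\mu(\{f_1>0\})<\lambda_0\mu(\{f_2>0\})$ for every $\mu$.
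\end{itemize}
Both hold for all free minimal $\Int^d$-actions (\cite{Niu-Zd}), and together they imply that $A$ has stable rank one (\cite{LN}).

Let $\mathcal A$ consist of the finite sums $\sum f_gu_g$. For $x\in X$, represent $A$ on $\ell^2(\Gamma)$ by $\pi_x(f)\delta_g=f(gx)\delta_g$ and $\pi_x(u_t)\delta_g=\delta_{tg}$. For $h\in\Mat_l(\mathcal A)$ and a finite set $F\subseteq\Gamma$, denote by $h_F\in\Mat_{l|F|}(\Cont(X))$ the compression of $x\mapsto\pi_x(h)$ to $\ell^2(F)^l$. Note that $h_{Fg}(x)=h_F(gx)$. For self-adjoint $h$, put
$$\iota_0(h)=\limsup_F\frac{\ind(h_F)}{|F|},$$
as $F$ becomes more and more invariant, and define the mean index $\iota$ by \eqref{iota}.

\begin{thm}\label{thm-dyn}
Assume {\rm(URP)} and {\rm(COS)}, and let $a\in\Mat_l(A)$ and $b\in\Mat_n(A)$ be self-adjoint. Then $a_+\precsim b_+$ if, and only if, {\rm(a)} or {\rm(b)} of Lemma \ref{abstract} holds.
\end{thm}

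\begin{proof}
Let us verify (I1). It is clear that $\iota_0(1_n)=n$. Suppose that $h<z^*h'z$, where $h'$ has size $l'$, and let $L$ be a finite set containing the identity and the support of $z$. Then $h_F<\zeta^*h'_{LF}\zeta$, where $\zeta$ is a compression of $z$. For any $\delta>0$, one has $h'_{LF}\leq(h'_F+\delta)\oplus\lambda1$ if $\lambda$ is large. By Lemma \ref{basic},
$$\ind(h_F)\leq\ind(h'_F)+l'|LF\setminus F|,$$
and (I1) follows.

For (I2), let $\mathbb E:A\to\Cont(X)$ be the canonical expectation, and put $\eps=\Vert\mathbb E(c)\Vert/3$. Choose $c'\in\mathcal A$ within $\eps$ of $c$. By freeness, there is $k:X\to[0,1]$, equal to $1$ at a maximum point of $\mathbb E(c)$, with $kc'k=k^2\mathbb E(c')$. Then $f_0=(k^2\mathbb E(c)-2\eps)_+$ is non-zero, and $f_0\precsim c$. Put $f=f_0-\delta$, where $0<\delta<\Vert f_0\Vert$. By minimality, for all sufficiently invariant $F$, a fixed positive fraction of the diagonal entries of $f_F$ are strictly positive at each point. Now use Lemma \ref{basic}(5).

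For (I3), let $h\in\Mat_l(\mathcal A)$ be self-adjoint, with $\iota_0(h)<n-2\kappa$ and $0<\kappa<1$. Let $K$ be a finite symmetric set containing the identity and the support of $h$, and write $F^\circ=\{g\in F:Kg\subseteq F\}$. Let us first show that
\begin{equation}\label{width-F}
w(h_F)\leq(n-\kappa)|F|\quad\textrm{for all sufficiently invariant }F.
\end{equation}
Fix $\eps>0$ with $(2l+1)\eps<\kappa$. By \cite{DHZ}, $\Gamma$ can be partitioned into right translates of finitely many sets $S$, which are as invariant as desired. Choose them with $\ind(h_S)\leq(n-2\kappa)|S|$ and $|S^\circ|>(1-\eps)|S|$. If $F$ is sufficiently invariant, the tiles $T\subseteq F$ cover all but $\eps|F|$ of its points, and so $D=F\setminus\bigcup_TT^\circ$ has at most $2\eps|F|$ points. Let $H$ be the direct sum of the matrices $h_T$ and of $-1$ on the uncovered points. Then $h_F-H$ is supported on $D\times D$, and hence $w(h_F)\leq w(H)+l|D|$. Applying Theorem \ref{converse} to each $h_S$, we obtain $w(H)\leq(n-2\kappa+\eps)|F|+C$, with $C$ independent of $F$. Since $|F|\to\infty$, this proves \eqref{width-F}.

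Now choose a new $\eps>0$, such that
\begin{equation}\label{eps}
2|K|\eps<\lambda_0\,\frac{\kappa(1-2\eps)}{2lm_0}.
\end{equation}
Take towers $(F_s,B_s)$ as in (URP), so invariant that $F_s^\circ$ satisfies \eqref{width-F}, $|F_s^\circ|>(1-\eps)|F_s|$, and $\kappa|F_s^\circ|\geq lm_0$. The closed set $X\setminus\bigcup_sF_s^\circ B_s$ has measure less than $2\eps$ for every $\mu$. The measure of a closed set is upper semicontinuous in $\mu$. So, by compactness, there are functions $k_s:X\to[0,1]$, compactly supported in $B_s$, such that
$$f=\sum_s\sum_{g\in F_s^\circ}u_gk_su_g^*$$
is equal to $1$ off a closed set $Z$ with $\mu(Z)<2\eps$ for every $\mu$. For the same reason, there is $f_1\in\Cont(X)^+$, equal to $1$ on $KZ$, with $\mu(\{f_1>0\})<2|K|\eps$ for every $\mu$. Since $h-fhf=f_1(h-fhf)f_1$, we have, in the Cuntz semigroup,
$$[h_+]\leq[(fhf)_+]+l[f_1].$$

The elements $u_{g'}ku_g^*$, with $g,g'\in F_s^\circ$ and $k\in\Cont_0(B_s)$, span a copy of $\bigoplus_s\Mat_{|F_s^\circ|}(\Cont_0(B_s))$. Since $KF_s^\circ\subseteq F_s$ and the levels of the towers are disjoint, $fhf$ is the matrix $\bigoplus_sk_s^2h_{F_s^\circ}$ over this algebra. Therefore
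$$[(fhf)_+]\leq\sum_sw(h_{F_s^\circ})[k_s].$$
Put $t_s=\lfloor\kappa|F_s^\circ|/lm_0\rfloor$, and let $f_2$ be the sum of $t_s$ of the functions $u_gk_su_g^*$ from each tower. Then $\mu(\{f_2>0\})\geq\kappa(1-2\eps)/2lm_0$ for every $\mu$. By \eqref{eps} and (COS), $[f_1]\leq m_0\sum_st_s[k_s]$. Altogether,
$$[h_+]\leq\sum_s\big(w(h_{F_s^\circ})+lm_0t_s\big)[k_s]\leq n\sum_s|F_s^\circ|[k_s]=n[f]\leq[1_n].$$
This proves (I3), and the theorem follows from Lemma \ref{abstract}.
\end{proof}

\begin{rem}
The results above determine the order of the Cuntz semigroup. They do not decide when two such semigroups, or the algebras themselves, are isomorphic. For example, consider Villadsen algebras with the same $\Kzero$-group and the same non-zero radius of comparison, one with the interval as seed space and one with the triod. Does the mean index distinguish them? If it does not, are they isomorphic?
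\end{rem}

\end{document}
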